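\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On stationary two-dimensional flows around a fast rotating obstacle of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}
We consider stationary Navier-Stokes flows driven by a fast rotating plane obstacle of arbitrary shape, on which the no-slip condition holds. We prove that the flow forgets the shape of the obstacle: it approaches, strongly in $H^1$ up to the boundary, a Rankine vortex whose rigid core contains the obstacle. In a circular vessel with a vorticity-free slip wall this holds for all solutions. In the exterior domain it holds for all solutions whose speed far from the obstacle is at most a fixed multiple of the speed of the obstacle. In both settings the torque of every solution is asymptotically at least that of the smallest disk about the axis which contains the obstacle.

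\medskip
\noindent{\bf Keywords}\, Navier-Stokes equations $\cdot$ rotating obstacle $\cdot$ inviscid limit $\cdot$ axisymmetrization $\cdot$ free boundary

\medskip
\noindent{\bf Mathematics Subject Classification}\, 35Q30 $\cdot$ 35R35 $\cdot$ 76D05 $\cdot$ 76D17

\section{Introduction}

A body rotating in a viscous fluid drags the fluid by friction. Unless it is a disk centered on the axis, it also pushes the fluid aside. The classical inviscid description retains the second effect and gives a potential flow which depends on the shape of the body \cite{La}. One may expect this flow, with some circulation and a boundary layer, to describe the fast rotation limit. We show that stationary flows behave differently. The fluid near the body locks to it, the two together fill a disk, and outside this disk the flow is a circular vortex.

We now set up the problem. The obstacle $K$ is the closure of a bounded simply connected domain of $\R^2$ with smooth boundary. It rotates with angular speed $\alpha>0$ about the origin, which need not belong to $K$. The case $\alpha<0$ follows by reflection. Let $B_r(x)$ be the open disk of center $x$ and radius $r$, and write $B_r=B_r(0)$, $B_\infty=\R^2$, $x^\perp=(-x_2,x_1)$. We put
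\[
R:=\max_{x\in K}|x|\,,\qquad \Omega:=B_L\setminus K\,,\qquad R<L\le\infty\,.
\]
A flow which is stationary in the frame of the obstacle satisfies
\begin{equation}\tag{NS$_\alpha$}\label{NS}
\left\{
\begin{aligned}
-\Delta w-\alpha(x^\perp\cdot\nabla w-w^\perp)+w\cdot\nabla w+\nabla p&=0\,,\quad \dv w=0 &&\text{in }\Omega\,,\\
w&=\alpha x^\perp &&\text{on }\partial K\,.
\end{aligned}\right.
\end{equation}
By a \emph{solution} we mean a pair $(w,p)$, smooth on $\overline\Omega$, which satisfies \eqref{NS} and
\begin{align}
&w\cdot x=0\,,\quad \rot w=0\quad\text{on }\partial B_L &&\text{if }L<\infty\,,\label{vessel}\\
&\nabla w\in L^2(\Omega)\,,\quad w(x)\to0\quad\text{as }|x|\to\infty &&\text{if }L=\infty\,.\label{exterior}
\end{align}
Condition \eqref{vessel} is the slip condition of Lions \cite{Li}, a special case of Navier's law. It is a natural truncation of \eqref{exterior}, because the vortex $x^\perp/|x|^2$ satisfies both. The torque exerted by the obstacle on the fluid is
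\[
M:=-\int_{\partial K}x^\perp\cdot(\nabla w+\nabla w^\top-pI)\,n\dd s\,,
\]
where the normal $n$ points into the fluid. It is positive by Proposition \ref{prop.torque} below. The circular flow around a disk of radius $\rho$ has torque $4\pi\alpha\rho^2$, so we define the \emph{effective radius} of a solution by
\[
\rho:=\Big(\frac{M}{4\pi\alpha}\Big)^{1/2}.
\]

We first recall what is known. For obstacles of general shape, the available descriptions of the flow concern slow rotation. Hishida \cite{Hi} proved that rotation removes the Stokes paradox. Higaki, Maekawa and Nakahara \cite{HMN} constructed solutions for small $\alpha$, and Hishida and Kyed \cite{HK} determined the far field of small solutions. Fast rotation was studied by Gallagher, Higaki and Maekawa \cite{GHM}, whose work is our starting point. They took $K$ to be a disk, added an external force, and showed that the solution near the explicit vortex becomes axisymmetric as $\alpha\to\infty$. Hillairet and Wittwer \cite{HW} had earlier perturbed the boundary data of this vortex.

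The theory of closed streamlines at high Reynolds number goes back to Prandtl and Batchelor \cite{Ba}, who predicted that the vorticity is constant in each eddy. Such flows were constructed in a disk and in an annulus by Fei, Gao, Lin and Tao \cite{FGLT1,FGLT2}, and outside a disk by Pan and Zhao \cite{PZ}. In all these works on fast flows the boundary is circular, and particular solutions are built near a known circular flow. For noncircular domains, Drivas, Iyer and Nguyen \cite{DIN} constructed the boundary layer. They also proved a Prandtl-Batchelor theorem, assuming strong convergence to a flow with a single eddy.

The present results differ from these in three respects.

\medskip
\noindent(1) The obstacle has any shape and any position relative to the axis.

\noindent(2) The solutions are not assumed to be close to a given flow, and nothing is assumed about their streamlines.

\noindent(3) The convergence is strong in $H^1$ up to the no-slip boundary.
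\medskip

The limit flow is the Rankine vortex
\[
U_\rho(x):=\min\Big\{1,\frac{\rho^2}{|x|^2}\Big\}\,x^\perp\,.
\]
Our first result concerns the vessel, where no hypothesis on the solutions is needed.

\begin{theorem}\label{thm.1}
Let $L<\infty$. For every $\alpha>0$ there exists a solution. For every $\varepsilon>0$ there is $\alpha_0=\alpha_0(K,L,\varepsilon)$ such that, if $\alpha\ge\alpha_0$, every solution satisfies $R-\varepsilon\le\rho\le L$ and
\begin{equation}\label{main}
\big\|\alpha^{-1}w-U_\rho\big\|_{H^1(\Omega)}\le\varepsilon\,.
\end{equation}
\end{theorem}

Our second result concerns the exterior domain.

\begin{theorem}\label{thm.2}
Let $L=\infty$.

\noindent{\rm(i)} There is an absolute constant $C$ such that every solution satisfies
\begin{equation}\label{rho.speed}
\rho\le C\Big(r+\alpha^{-1}\sup_{|x|\ge r}|w(x)|+\alpha^{-1/2}\Big)\qquad\text{for all }r\ge R\,.
\end{equation}

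\noindent{\rm(ii)} For all $\varepsilon,\Lambda>0$ there is $\alpha_0=\alpha_0(K,\Lambda,\varepsilon)$ such that, if $\alpha\ge\alpha_0$, every solution satisfies $\rho\ge R-\varepsilon$, and every solution with $\rho\le\Lambda$ satisfies \eqref{main}.
\end{theorem}

Thus exterior flows can avoid the Rankine vortex in only one way: outside every fixed disk, the largest speed of the fluid must exceed that of the obstacle by a factor tending to infinity.

Estimate \eqref{main} shows that the vorticity in $B_R\setminus K$ is close to $2\alpha$. Hence the potential flow is not the limit, unless $K=\overline{B_R}$. It also shows that boundary layers and shear layers carry a vanishing fraction of the Dirichlet integral. Finally, in both settings and for all solutions,
\[
M\ge(4\pi R^2-o(1))\,\alpha\qquad\text{as }\alpha\to\infty\,.
\]
The constant is attained by the disk. A thin blade therefore needs asymptotically at least as much torque as the whole disk $\overline{B_R}$.

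\begin{remark}
We do not prove that $\rho\to R$, and the proof gives no rate of convergence. For $L=\infty$ we classify solutions but do not construct them, and we do not exclude families with $\rho\to\infty$.
\end{remark}

The proof starts from the identity $\int\omega^2=2\int\omega=4\pi\rho^2$, where $\omega=\alpha^{-1}\rot w$ is extended by $2$ in $K$. When $\rho$ is bounded it yields a weak limit, whose streamfunction $\psi$ relative to the obstacle is locally in $H^2$. We call the components of $\{\psi\neq0\}$ \emph{cells}. Using a function introduced by Amick \cite{Am}, we show that $\Delta\psi$ is constant in each cell. At this stage there may be infinitely many cells, with unrelated and unbounded constants. The main step is the following rigidity theorem, in which $\psi_\rho$ vanishes in $B_\rho$ and equals $\frac12(|x|^2-\rho^2)-\rho^2\log(|x|/\rho)$ outside.

\begin{theorem}\label{thm.3}
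Let $\psi\in H^2(B_r)$ for every finite $r\le L$. If $L<\infty$, assume that $\psi$ equals a constant $m$ on $\partial B_L$. If $L=\infty$, assume that $\nabla\psi-x\in L^4(\R^2)$ and $\nabla^2\psi-I\in L^2(\R^2)$. Let the outer cell $\cO$ be the cell adjacent to $\partial B_L$ if $m\ne0$, and the unbounded cell if $L=\infty$. Suppose that

\noindent{\rm(a)} $\psi=0$ on $K$, and $\Delta\psi$ is constant in each cell;

\noindent{\rm(b)} if $\cO$ is defined, then $\Delta\psi=2$ in $B_L\setminus A$, where $A$ is the component of the compact set $B_L\setminus\cO$ which contains $K$.

\noindent Then $\psi=\psi_\rho$ for some finite $\rho\in[R,L]$.
\end{theorem}

Rotating vortex patches whose vorticity is positive and at most twice the angular speed are known to be radial; see Hmidi \cite{Hm} and G\'omez-Serrano, Park, Shi and Yao \cite{GPSY}. Here the vorticity has no sign and no bound, and we use instead that $\psi$ vanishes on an open set. The key observation is that the monotonicity formula of Weiss \cite{We} for the classical obstacle problem holds under (a), whatever the constants are. A variant of it gives unique continuation, as for sublinear equations \cite{SW,ST}. Consequently eddies can touch the rigid core only where the outer cell touches it too. We then show, in the spirit of Caffarelli \cite{Ca}, that the Weiss density on the boundary of the core is $\pi/4$ or $\pi/2$. A global comparison excludes $\pi/2$, and the value $\pi/4$ leaves no room for eddies.

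Section \ref{sec.pre} collects facts valid for every $\alpha$. Theorem \ref{thm.3} is proved in Section \ref{sec.limit}, and Theorems \ref{thm.1} and \ref{thm.2} in Section \ref{sec.fast}. The appendix contains a decay estimate needed only for $L=\infty$.

\section{Preliminaries}\label{sec.pre}

\subsection{The relative streamfunction}

Let $(w,p)$ be a solution. Put $\nu=1/\alpha$ and $u=w/\alpha$, extend $u$ by $x^\perp$ in $K$, and let $\omega=\rot u$. The relative velocity $v=u-x^\perp$ can be written as $v=-\nabla^\perp\psi$ in $B_L$, where $\nabla^\perp=(-\partial_2,\partial_1)$ and
\[
\nabla\psi=x+u^\perp\,,\qquad \psi=0\ \text{ on }K\,,\qquad \zeta:=\Delta\psi=2-\omega\,.
\]
If $L<\infty$, then $\psi$ is constant on $\partial B_L$. With the Bernoulli function $\Phi=\nu^2p+\frac12|v|^2+2\psi-\frac12|x|^2$, defined up to a constant, the momentum equation reads
\begin{equation}\label{bern}
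\nabla\Phi=\zeta\nabla\psi-\nu\nabla^\perp\zeta\qquad\text{in }\Omega\,.
\end{equation}
Its curl is
\begin{equation}\label{vort}
\nu\Delta\omega=v\cdot\nabla\omega\qquad\text{in }\Omega\,,
\end{equation}
so $\omega$ obeys the maximum principle. Let $\xi$ be a Lipschitz function which is constant on $\partial K$ and constant on $\partial B_L$ (near infinity if $L=\infty$). Multiplying \eqref{bern} by $\nabla^\perp\xi$ gives
\begin{equation}\label{weak}
\nu\int_\Omega\nabla\zeta\cdot\nabla\xi=\int_\Omega\zeta\,\nabla\psi\cdot\nabla^\perp\xi\,.
\end{equation}

\subsection{Torque and enstrophy}

The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem.decay}
Let $L=\infty$, $\ell>R$ and $\ell\ge\sqrt\nu$. Suppose that, for some constant $c_0$,
\begin{equation}\label{hyp.decay}
|u|\le\tfrac12|x|\,,\qquad \big|2\psi+c_0-|x|^2\big|\le\tfrac12|x|^2\qquad\text{for }|x|\ge\ell\,.
\end{equation}
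Then $\|e^{c|x|/\ell}\omega\|_{L^2(\R^2)}\le C\|\omega\|_{L^2(\R^2)}$ with absolute constants $c,C>0$. Moreover $\omega(x)\to0$ as $|x|\to\infty$.
\end{lemma}

The lemma applies to every solution. Indeed, let $r\ge R$ and $V=\sup_{|x|\ge r}|u|$. Choose $c_0$ so that $2\psi+c_0-|x|^2$ vanishes at a point of $\partial B_r$. This function has gradient $2u^\perp$, so it is bounded by $2\pi V|x|$ for $|x|\ge r$. Hence \eqref{hyp.decay} holds with
\begin{equation}\label{ell}
\ell=r+4\pi V+\sqrt\nu\,.
\end{equation}

\begin{proposition}\label{prop.torque}
Every solution satisfies
\begin{equation}\label{budget}
\int_{B_L}\omega^2=2\int_{B_L}\omega=\frac M\alpha=4\pi\rho^2\,.
\end{equation}
In particular $\rho\le L$, and \eqref{rho.speed} holds if $L=\infty$. Furthermore, with $C$ depending only on $L$,
\begin{equation}\label{divcurl}
\|u-U_\rho\|_{H^1(B_L)}\le C\big\|(1+|x|)^3(\omega-2\,\one_{B_\rho})\big\|_{L^2(B_L)}\,.
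\end{equation}
\end{proposition}

\begin{proof}
Take $\xi=F(\psi)$ in \eqref{weak}. The right side vanishes. Since $\nabla\psi=0$ on $K$ and $\omega=0$ on $\partial B_L$, an integration by parts gives
\[
\int_{B_L}\omega\big(F'(\psi)\zeta+F''(\psi)|\nabla\psi|^2\big)=0\,.
\]
If $L<\infty$, take $F(t)=t$. If $L=\infty$, take $F'(t)=\chi(t/T)$, where $\chi$ is smooth, $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Then $F''(\psi)|\nabla\psi|^2$ is bounded uniformly in $T\ge1$, and $\omega\in L^1$ by Lemma \ref{lem.decay}, so we may let $T\to\infty$. In both cases $\int\omega(2-\omega)=0$.

Define $\rho'>0$ by $\int\omega^2=2\int\omega=4\pi\rho'^2$. The Cauchy-Schwarz inequality gives $\rho'\le L$. If $L=\infty$, Lemma \ref{lem.decay} gives $\int\omega\le C\ell\|\omega\|_{L^2}$, so $\rho'\le C\ell$ with $\ell$ as in \eqref{ell}.

The field $u-U_{\rho'}$ is solenoidal, and its vorticity $f=\omega-2\,\one_{B_{\rho'}}$ has integral zero. For $L<\infty$, inequality \eqref{divcurl} with $\rho'$ in place of $\rho$ is the usual estimate for tangent fields in a disk. For $L=\infty$ it follows from the Biot-Savart law, Plancherel's theorem, and the bound $|\hat f(k)|\le|k|\,\||x|f\|_{L^1}$.

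It remains to show that $\rho'=\rho$. By \eqref{NS}, the field
\[
\big(\nu\nabla u+\nu\nabla u^\top-\nu^2pI\big)x^\perp-(x^\perp\cdot u)\,v
\]
is solenoidal in $\Omega$. We compare its fluxes through $\partial K$ and $\partial B_r$. With $u_r,u_\theta$ the polar components and a bar for the angular mean, this gives
\[
\frac M\alpha=2\int_{B_r}\omega-2\pi r^2\,\overline\omega+2\pi\alpha r^2\,\overline{u_ru_\theta}\,.
\]
If $L<\infty$, the last two terms vanish at $r=L$. If $L=\infty$, then $\overline{u_r}=0$ implies $|\overline{u_ru_\theta}|\le\overline{|u-U_{\rho'}|^2}$. Both terms are then integrable at infinity for the measure ${\rm d}r/r$, so they tend to zero along a sequence of radii.
\end{proof}

\subsection{Two lemmas on curves}

Amick \cite{Am} observed that $\Phi-\zeta\psi$ is monotone along the level curves of the vorticity. We use this in the following form, which requires no bound for $\zeta$ on the inner curve.

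\begin{lemma}\label{lem.amick}
Let $\Gamma\subset\Omega$ be a smooth Jordan curve surrounding $K$, and let $\eta=\max_\Gamma(|\Phi|+|\psi|)$. In the part $G$ of $\overline\Omega$ lying on or outside $\Gamma$,
\begin{equation}\label{amick}
|\Phi-\zeta\psi|\le\eta\,(1+|\zeta|)\,.
\end{equation}
\end{lemma}

\begin{proof}
Put $\gamma=\Phi-\zeta\psi$. By \eqref{bern}, $\nabla\gamma=-\psi\nabla\zeta-\nu\nabla^\perp\zeta$, so $\nabla^\perp\zeta\cdot\nabla\gamma=-\nu|\nabla\zeta|^2$. Let $c\ne2$ be a regular value of $\zeta$. The set $G\cap\{\zeta=c\}$ is compact and does not meet $\partial B_L$, and $\gamma$ has no critical point along it. Hence the extrema of $\gamma$ on this set lie on $\Gamma$, where $|\gamma|\le\eta(1+|c|)$.

By Sard's theorem and continuity, \eqref{amick} holds on the closure $G'$ of $\Gamma\cup(G\cap\{\nabla\zeta\ne0\})$. On each component of $G\setminus G'$ both $\zeta$ and $\gamma$ are constant, and the closure of the component meets $G'$. Thus \eqref{amick} holds there too.
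\end{proof}

\begin{lemma}\label{lem.curves}
Let a bounded collar $G$ be smoothly foliated by compact curves $\Gamma_t$, $t\in I$. Let $f_j$ be continuous functions, bounded in $W^{1,3/2}(G)$. Then there are $t_j\in I$ such that $\max_{\Gamma_{t_j}}|f_j|$ is bounded. If $f_j\rightharpoonup0$, they can be chosen so that this maximum tends to zero.
\end{lemma}

\begin{proof}
We have $\int_I\max_{\Gamma_t}|f|^{3/2}\dd t\le C\|f\|_{L^{3/2}(G)}^{1/2}\|f\|_{W^{1,3/2}(G)}$. Combine this with Rellich's theorem.
\end{proof}

\section{Analysis of the limit system}\label{sec.limit}

In this section $\psi$ satisfies the hypotheses of Theorem \ref{thm.3}, and $\Phi:=\psi\Delta\psi$. If $L=\infty$, Morrey's inequality gives $\psi=\frac12|x|^2+O(|x|^{1/2})$ at infinity, so there is exactly one unbounded cell.

For each cell $G$, the function $\psi\one_G$ is in $H^1_{loc}(B_L)$ and has gradient $\one_G\nabla\psi$. Multiplying by the value of $\Delta\psi$ in $G$ and summing over the cells, we find
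\begin{equation}\label{euler}
\Phi\in W^{1,1}_{loc}(B_L)\,,\qquad \nabla\Phi=\Delta\psi\,\nabla\psi\,.
\end{equation}
Every cell other than $\cO$ is bounded, and $\psi$ vanishes on its boundary. The maximum principle and (b) therefore give
\begin{equation}\label{sign}
\Phi\le0\quad\text{in }B_L\setminus\cO\,,\qquad \Phi=2\psi\quad\text{in }\cO\,,
\end{equation}
where $\cO=\emptyset$ if $m=0$.

\subsection{Monotonicity and unique continuation}

Fix $x\in B_L$. Let $y$ be the position relative to $x$, and put $\dot\psi=y\cdot\nabla\psi$. For $0<r<\dist(x,\partial B_L)$ set
\[
D(r)=\int_{B_r(x)}|\nabla\psi|^2\,,\qquad P(r)=\int_{B_r(x)}\Phi\,,\qquad H(r)=\frac1r\int_{\partial B_r(x)}\psi^2\,.
\]
Since $\dv(\psi\nabla\psi)=|\nabla\psi|^2+\Phi$, we have
\begin{equation}\label{DPH}
D+P=\tfrac12rH'\,.
\end{equation}
For $k\ge2$ define
\[
Y_k=\big(\tfrac12|\nabla\psi|^2+\Phi\big)y-(\dot\psi-k\psi)\nabla\psi\,,\qquad
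X_k=\frac{Y_k}{|y|^{2k}}-\frac{k^2\psi^2\,y}{|y|^{2k+2}}\,.
\]
From \eqref{euler} we obtain $\dv Y_k=k|\nabla\psi|^2+(k+2)\Phi$. It follows that
\begin{align}
\dv X_k&=\frac{2k(\dot\psi-k\psi)^2}{|y|^{2k+2}}-\frac{(k-2)\Phi}{|y|^{2k}}\qquad(y\neq0)\,,\label{divX}\\
\int_{\partial B_r(x)}X_k\cdot n&=r^{-2k}\big(kD+(k+2)P-k^2H\big)\,.\label{fluxX}
\end{align}

\begin{lemma}\label{lem.uc}
If $\psi$ vanishes near $x$, and $\Phi\le0$ in a disk $B_s(x)\subset B_L$, then $\psi=0$ in $B_s(x)$.
\end{lemma}

\begin{proof}
The flux \eqref{fluxX} is zero for small $r$, and it is nondecreasing for $r<s$ by \eqref{divX}. Since $P\le0$, this gives $kH(r)\le D(r)$ for all $k\ge2$. Hence $H(r)=0$.
\end{proof}

If $L<\infty$ and $m\le0$, then $\Phi\le0$ everywhere. By Lemma \ref{lem.uc} the interior of $\{\psi=0\}$ is then closed in $B_L$, so $\psi=0=\psi_L$. This proves Theorem \ref{thm.3} in that case. \emph{From now on $L=\infty$ or $m>0$}, so that $\psi>0$ in $\cO$.

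Let the \emph{core} $Z$ be the component of the interior of $\{\psi=0\}$ which contains the interior of $K$. Then
\begin{equation}\label{Z}
\overline Z\subset A\,,\qquad \partial Z\subset\overline\cO\,.
\end{equation}
The first inclusion holds because $\overline Z$ is connected. For the second, suppose that $x\in\partial Z\setminus\overline\cO$. Lemma \ref{lem.uc}, applied at a nearby point of $Z$, shows that $\psi$ vanishes near $x$. This gives $x\in Z$, which is absurd.

We introduce the rescaled functions and the Weiss energy:
\begin{gather*}
\psi_{x,r}(y)=r^{-2}\psi(x+ry)\,,\qquad N(x,r)=\|\psi_{x,r}\|_{L^2(\partial B_1)}=r^{-2}H^{1/2}\,,\\
W(x,r)=r^{-4}(D+2P-2H)\,.
\end{gather*}
The flux of $X_2$ through $\partial B_r(x)$ is $2W$. Hence \eqref{divX} and \eqref{DPH} give
\begin{align}
r\partial_rW&=2\,\|r\partial_r\psi_{x,r}\|_{L^2(\partial B_1)}^2\,,\label{weiss}\\
W&=r^{-4}P+\tfrac12\,r\partial_r(N^2)\,.\label{weiss2}
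\end{align}
In particular $W$ is nondecreasing in $r$.

\subsection{A strict bound for the density}

\begin{lemma}\label{lem.upper}
For every $x\in B_L$ we have $W(x,r)\le\pi/2$ and $W(x,0+)<\pi/2$.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{upper}
W(x,r)+2\int_{B_L\setminus B_r(x)}\frac{(\dot\psi-2\psi)^2}{|y|^6}\le\frac\pi2\,.
\end{equation}
This implies the lemma. Indeed, if $W(x,0+)=\pi/2$, then $\psi$ is homogeneous of degree two about $x$. Every ray from $x$ meets $\cO$, so $\psi>0$ away from $x$. This contradicts $\psi=0$ on $K$.

If $L=\infty$, then $\psi_{x,r}\to\frac12|y|^2$ in $H^2(B_1)$ as $r\to\infty$. Thus $W(x,\infty)=3\int_{B_1}|y|^2-\pi=\pi/2$, and \eqref{upper} follows from \eqref{divX}.

Let $L<\infty$. The left side of \eqref{upper} equals $\frac12\int_{\partial B_L}X_2\cdot n$. By (b), $\psi$ is smooth up to $\partial B_L$. There $\psi=m$, $\Phi=2m$ and $\nabla\psi=\psi_nn$. With $h=y\cdot n>0$,
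\[
Y_2\cdot n=2mh+2m\psi_n-\tfrac12h\psi_n^2\le2mh+\frac{2m^2}h\,.
\]
Write $\partial B_L$ as $|y|=l(\theta)$ in polar coordinates about $x$, and put $t=m/l^2$. Then $h\dd s=l^2\dd\theta$ and $l^2/h^2=1+l'^2/l^2$. Consequently
\begin{equation}\label{upper2}
\frac12\int_{\partial B_L}X_2\cdot n\le\int_0^{2\pi}\Big(t-t^2+\frac{t'^2}4\Big)\dd\theta\,.
\end{equation}
We may assume that $x=(aL,0)$ with $0\le a<1$. Put $S=(1-a^2\sin^2\theta)^{1/2}$. Then $L/l=(S+a\cos\theta)/(1-a^2)$, so for some $b>0$,
\[
t=b\,(1+a^2\cos2\theta+2af)\,,\qquad f=S\cos\theta\,.
\]
The function $f$ has only odd Fourier modes, and the mode $\cos2\theta$ contributes nothing to \eqref{upper2}. The right side of \eqref{upper2} is therefore
\[
2\pi(b-b^2)+a^2b^2\int_0^{2\pi}(f'^2-4f^2)\dd\theta\,.
\]
Since $|\cos\theta|\le S\le1$, we have $|f'|\le|\sin\theta|(1+|\cos\theta|)$ and $f^2\ge\cos^4\theta$. Hence $\int f'^2\le5\pi/2$ and $4\int f^2\ge3\pi$. As $b-b^2\le1/4$, this proves \eqref{upper}.
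\end{proof}

\subsection{Blow-up at the boundary of the core}

For $x\in Z$, the energy $W(x,r)$ vanishes when $r$ is small. By monotonicity in $r$ and continuity in $x$,
\begin{equation}\label{Wpos}
0\le W(x,r)\le\pi/2\qquad\text{for }x\in\overline Z\,.
\end{equation}
This lower bound replaces the missing bound on $\Delta\psi$.

\begin{lemma}\label{lem.growth}
For $x\in\overline Z$ and $0<s<r<\frac12\dist(A,\partial B_L)$,
\begin{gather}
|N(x,r)-N(x,s)|^2\le\tfrac12\big(W(x,r)-W(x,s)\big)\log\frac rs\le\log\frac rs\,,\label{growth}\\
\int_{B_r(x)}\big(|\nabla\psi|^2+|\Phi|\big)\le Cr^4\big(1+N(x,2r)^2\big)\,.\label{cacc}
\end{gather}
\end{lemma}

\begin{proof}
The first line follows from \eqref{weiss}, \eqref{Wpos} and the Cauchy-Schwarz inequality. Since $W\ge0$, we have $-P\le D/2$, so $D\le rH'$ by \eqref{DPH}. Thus $H$ is nondecreasing and $D(r)\log2\le H(2r)$. By \eqref{sign}, $\Phi\le2|\psi|$. Therefore
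\[
\int_{B_r(x)}|\Phi|\le4\int_{B_r(x)}|\psi|-P\le Cr^2H(r)^{1/2}+\tfrac12D(r)\,,
\]
and \eqref{cacc} follows.
\end{proof}

\begin{proposition}\label{prop.blowup}
Let $x_j\in\partial Z$ and $r_j\to0$. Suppose that $W(x_j,tr_j)\to W_*$ for every $t>0$, with $W_*$ independent of $t$. Put $A_j=(A-x_j)/r_j$ and $\cO_j=(\cO-x_j)/r_j$. Then $W_*\in\{\pi/4,\pi/2\}$. If $W_*=\pi/4$, there are a subsequence and a unit vector $e$ such that each compact subset of $\{y\cdot e>0\}$ is eventually disjoint from $A_j$, and each compact subset of $\{y\cdot e<0\}$ is eventually disjoint from $\overline{\cO_j}$.
\end{proposition}

\begin{proof}
We pass to subsequences freely, and $(r,\theta)$ are the polar coordinates of $y$.

\smallskip
\noindent\emph{Step 1: compactness.} Put $\lambda_j=1+N(x_j,r_j)$ and
\[
\varphi_j=\lambda_j^{-1}\psi_{x_j,r_j}\,,\qquad \Phi_j=\varphi_j\Delta\varphi_j\,,\qquad q_j=\Phi_j-\tfrac12|\nabla\varphi_j|^2\,.
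\]
By Lemma \ref{lem.growth}, $\varphi_j$ is bounded in $H^1_{loc}(\R^2)$, and $\Phi_j$, $q_j$ are bounded in $L^1_{loc}(\R^2)$. So $\varphi_j\rightharpoonup\varphi$ in $H^1_{loc}$, $\Phi_j\rightharpoonup\Phi_*$ and $q_j\rightharpoonup q$ as measures, and $1/\lambda_j\to\kappa\in[0,1]$. By \eqref{weiss} and the hypothesis,
\[
r\partial_r\varphi_j-2\varphi_j\to0\qquad\text{in }L^2_{loc}(\R^2\setminus\{0\})\,.
\]
Hence $\partial_r\varphi_j$ converges strongly in this space, and $\varphi=r^2g(\theta)$ with $g\in H^1$. In particular $\varphi$ is continuous. Compactness of the trace gives $\|g\|_{L^2}=1-\kappa$.

\smallskip
\noindent\emph{Step 2: $q=0$.} The angular component of \eqref{euler} can be written as
\[
\partial_\theta\big(q_j+(\partial_r\varphi_j)^2\big)=r^{-1}\partial_r\big(r\,\partial_r\varphi_j\,\partial_\theta\varphi_j\big)\,.
\]
Step 1 allows us to pass to the limit away from the origin. The right side tends to $8r^2gg'=\partial_\theta\big((\partial_r\varphi)^2\big)$. Thus $\partial_\theta q=0$, and the measure $q$ is invariant under rotations.

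Let $0\le t\le T$. The set $\overline Z$ is connected and has positive diameter. For large $j$ there is therefore a point $z_j=x_j+r_jy_j\in\overline Z$ with $|y_j|=t$. We have
\[
\lambda_j^{-1}N(z_j,r_j)=\|\varphi_j\|_{L^2(\partial B_1(y_j))}\le C_T\,.
\]
Lemma \ref{lem.growth}, applied at $z_j$, now gives
\[
\int_{B_s(y_j)}|q_j|\le C_T\,s^4|\log s|\qquad(0<s<\tfrac12)\,.
\]
We pass to the limit and use the invariance under rotations. This yields $|q|(B_s(y))\le C_Ts^4|\log s|$ for all $|y|\le T$ and $s<1/4$. Covering $B_T$ by $O(s^{-2})$ such disks and letting $s\to0$, we obtain $q=0$.

\smallskip
\noindent\emph{Step 3: only the outer cell survives.} Let $h_j=\varphi_j\one_{\cO_j}\ge0$. These functions are continuous and bounded in $H^1_{loc}$; let $h$ be their weak limit. By \eqref{sign}, $\Phi_j\le2h_j/\lambda_j$. Since $q=0$, lower semicontinuity gives
\begin{equation}\label{squeeze}
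\tfrac12|\nabla\varphi|^2\le\Phi_*\le2\kappa h\,.
\end{equation}
By homogeneity $2|\varphi|\le r|\nabla\varphi|$, so $\varphi=0$ almost everywhere on $\{h=0\}$. Also $h_j(\varphi_j-h_j)=0$ implies $h(\varphi-h)=0$. Hence $\varphi=h\ge0$.

If $\kappa=0$, then \eqref{squeeze} gives $\varphi=0$, contrary to $\|g\|_{L^2}=1$. So $\lambda_j$ is bounded. We may therefore drop this normalization: from now on $\varphi_j=\psi_{x_j,r_j}$, and \eqref{squeeze} holds with $\kappa=1$.

\smallskip
\noindent\emph{Step 4: identification of the limit.} Suppose that $y_j\in A_j$ and $y_j\to y$ with $\varphi(y)>0$. Choose $s>0$ so that $\varphi>0$ on $\overline{B_{2s}(y)}$. The set $A_j$ is connected and contains $0$. For large $j$ it meets each circle $\partial B_t(y)$ with $s<t<2s$, so $h_j$ has a zero on each of them. But by Lemma \ref{lem.curves}, $h_j-\varphi$ tends to zero uniformly on suitably chosen circles of this family. This is a contradiction. Hence compact subsets of $\{\varphi>0\}$ are eventually disjoint from $A_j$.

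On such subsets $\Delta\varphi_j=2$ by (b), so the convergence is smooth. Since $q=0$, we get $\Delta\varphi=2$ and $|\nabla\varphi|^2=4\varphi$ in $\{\varphi>0\}$. That is,
\[
g''+4g=2\,,\qquad g'^2+4g^2=4g\qquad\text{where }g>0\,.
\]
Thus each component of $\{g>0\}$ is an arc of length $\pi$ on which $g=\cos^2(\theta-\theta_0)$. It follows that $\varphi$ is $0$, or $(y\cdot e)_+^2$, or $(y\cdot e)^2$, for a unit vector $e$. In each case \eqref{squeeze} gives $\Phi_*=2\varphi$.

Next let $z\in\cO_j$. The function $h_j-\frac12|y-z|^2$ is harmonic in $\cO_j\cap B_s(z)$, positive at $z$, and negative on $\partial\cO_j\cap\overline{B_s(z)}$. Hence $\max_{\partial B_s(z)}h_j\ge s^2/2$. Since $h_j$ is subharmonic, $\int_{B_{2s}(z)}h_j\ge\pi s^4/2$. Therefore every limit of points of $\overline{\cO_j}$ lies in the support of $\varphi$. By \eqref{Z} the origin is such a limit, so $\varphi\not\equiv0$.

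Finally, integrate \eqref{weiss2} over $(r_j,2r_j)$ against ${\rm d}r/r$. The contribution of $N^2$ tends to zero by \eqref{growth}, and we obtain $W_*=\int_{B_1}2\varphi$. This equals $\pi/4$ if $\varphi=(y\cdot e)_+^2$, and $\pi/2$ if $\varphi=(y\cdot e)^2$. All the assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm.3}}

We apply Proposition \ref{prop.blowup} with a fixed center. Together with Lemma \ref{lem.upper}, it shows that $W(x,0+)=\pi/4$ for all $x\in\partial Z$. By Dini's theorem, $W(x,r)\to\pi/4$ uniformly on $\partial Z$. The proposition therefore applies, with $W_*=\pi/4$, to all sequences $x_j\in\partial Z$ and $r_j\to0$. Consequently there is $r_0>0$ with the following property. For $x\in\partial Z$ and $0<r\le r_0$ there is a unit vector $e$ such that the caps
\[
Q^\pm=\big\{z\in B_r(x):\ \pm(z-x)\cdot e>r/10\big\}
\]
satisfy $Q^+\cap A=\emptyset$ and $Q^-\cap\overline\cO=\emptyset$.

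We claim that $Q^-\subset Z$. By \eqref{Z}, $Q^+$ is disjoint from $Z$, while $Q^-$ is either contained in $Z$ or disjoint from it. The continuous function
\[
\mu(x,r)=\frac{|Z\cap B_r(x)|}{\pi r^2}
\]
exceeds $2/5$ in the first case and is less than $1/5$ in the second. Let $z\in Z$ be close to $x$, and let $x'\in\partial Z$ be a nearest point to $z$. Then $\mu(x',2|z-x'|)\ge1/4$. By continuity in $r$, $\mu(x',r)>2/5$ for all $r\le r_0$. Letting $z\to x$ proves the claim.

Suppose that $A\ne\overline Z$. Since $A$ is connected, there is $z\in A$ with $0<d:=\dist(z,\overline Z)<r_0/2$. Let $x\in\partial Z$ be a nearest point to $z$, and take $r=2d$. As $z\notin Q^+$, we have $(z-x)\cdot e\le d/5$. Then $z-\frac d2e\in Q^-\subset Z$, which contradicts the definition of $d$. Hence $A=\overline Z$.

Now $\psi=0$ on $A$ and $\Delta\psi=2$ outside $A$. So $\Delta\psi=2-2\,\one_A$ almost everywhere, $\psi\in C^1$, and $\nabla\psi=0$ on $A$. The function $x^\perp\cdot\nabla\psi$ is continuous, harmonic in $B_L\setminus A$, and zero on $A$. If $L<\infty$, it vanishes on $\partial B_L$. If $L=\infty$, the condition $\nabla\psi-x\in L^4$ gives
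\[
\nabla\psi(x)=x-\frac1\pi\int_A\frac{x-z}{|x-z|^2}\dd z\,,
\]
so $x^\perp\cdot\nabla\psi\to0$ at infinity. In both cases the maximum principle shows that $\psi$ is radial. Therefore $\cO=\{\rho<|x|<L\}$ for some $\rho$, $A=\overline{B_\rho}$, and $\psi=\psi_\rho$. Since $K\subset A$, we have $\rho\ge R$. \qed

\section{The fast rotation limit}\label{sec.fast}

Both main theorems will follow from the next statement.

\begin{proposition}\label{prop.limit}
Let $R<L\le\infty$ and $\alpha_j\to\infty$. Consider solutions whose effective radii $\rho_j$ are bounded. Then, along a subsequence, $\rho_j\to\rho\ge R$ and $\|u_j-U_{\rho_j}\|_{H^1(B_L)}\to0$.
\end{proposition}

We use the notation of Section \ref{sec.pre} with an index $j$. Constants are independent of $j$. We call an open set $G\subset\Omega$ \emph{admissible} if it is bounded and at positive distance from $K$. It may touch $\partial B_L$.

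\subsection{Uniform estimates}

By \eqref{budget}, $\omega_j$ is bounded in $L^2(B_L)$, and hence so is $\nabla u_j$. Since $\psi_j=0$ on $K$, the functions $\psi_j$ are bounded in $H^2(B_r)$ for each finite $r\le L$. After extraction, $\psi_j\to\psi$ weakly in $H^2(B_r)$, strongly in $H^1(B_r)$, and uniformly on $B_r$.

Let $\chi\in C_c^\infty(\R^2\setminus K)$, and multiply \eqref{vort} by $\chi^2\omega_j$, which vanishes on $\partial\Omega$. Ladyzhenskaya's inequality gives
\[
\nu_j\|\nabla(\chi\omega_j)\|_{L^2}^2\le C+C\|\chi\omega_j\|_{L^4}\le C+C\|\nabla(\chi\omega_j)\|_{L^2}^{1/2}\,.
\]
Using also \eqref{bern}, we obtain for admissible $G$
\begin{equation}\label{visc}
\nu_j\|\nabla\zeta_j\|_{L^2(G)}\le C_G\,\nu_j^{1/3}\,,\qquad \|\nabla\Phi_j\|_{L^{3/2}(G)}\le C_G\,.
\end{equation}

Next we use the no-slip condition to find curves near $\partial K$ on which $\Phi_j$ is almost constant. Similar arguments appear in the study of Leray's flux problem; see \cite{KPR}. Let $d=\dist(\cdot,K)$ and $\Gamma_t=\{d=t\}$. For small $t$ this is a smooth Jordan curve. Since $\nabla\psi_j=0$ on $\partial K$, Hardy's inequality bounds $\nabla\psi_j/d$ in $L^2$ near $\partial K$. By \eqref{bern} and \eqref{visc}, for small $s$,
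\[
\limsup_{j\to\infty}\int_{s^2}^s\frac{{\rm d}t}t\int_{\Gamma_t}|\nabla\Phi_j|\le\limsup_{j\to\infty}\int_{\{0<d<s\}}|\zeta_j|\,\frac{|\nabla\psi_j|}d\le C\,,
\]
with $C$ independent of $s$. For large $j$, the oscillation of $\Phi_j$ is thus at most $C/|\log s|$ on some $\Gamma_t$ with $t<s$. A diagonal argument gives $t_j\to0$ such that the oscillation of $\Phi_j$ on $\Gamma_{t_j}$ tends to zero. We normalize $\Phi_j$ to vanish at a point of this curve. Then
\[
\eta_j:=\max_{\Gamma_{t_j}}\big(|\Phi_j|+|\psi_j|\big)\to0\,,
\]
and Lemma \ref{lem.amick} gives
\begin{equation}\label{key}
|\Phi_j-\zeta_j\psi_j|\le\eta_j(1+|\zeta_j|)\qquad\text{outside }\Gamma_{t_j}\,.
\end{equation}
In particular $\Phi_j$ is bounded in $W^{1,3/2}(G)$ for admissible $G$. Since $\zeta_j=2-\omega_j$, we also have
\begin{equation}\label{key2}
\big(|\psi_j|-\eta_j\big)|\omega_j|\le|\Phi_j-2\psi_j|+3\eta_j\qquad\text{outside }\Gamma_{t_j}\,.
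\end{equation}

\begin{lemma}\label{lem.tight}
If $L=\infty$, there is $c>0$ such that $\|e^{c|x|}\omega_j\|_{L^2(\R^2)}\le C$ for large $j$.
\end{lemma}

\begin{proof}
We know that $\|\nabla u_j\|_{L^2}\le C$ and that $u_j=x^\perp$ on $K$. Comparing means over a chain of dyadic disks gives $\|u_j\|_{H^1(B_1(x))}\le C\log(2+|x|)$. By Morrey's inequality,
\[
\big|2\psi_j-|x|^2\big|\le C(1+|x|)\log(2+|x|)\,.
\]
Fix $r_1>R$ such that $\psi_j\ge1$ for $|x|\ge r_1$. By Lemma \ref{lem.curves} and \eqref{key2}, $|\omega_j|\le C$ on a circle of radius between $r_1$ and $r_1+1$. The maximum principle extends this bound to the exterior of the circle. Local elliptic estimates then give $|u_j|\le C\log|x|$ for $|x|\ge r_1+2$. Thus \eqref{hyp.decay} holds with $c_0=0$ and with $\ell$ independent of $j$, and Lemma \ref{lem.decay} applies.
\end{proof}

\subsection{Proof of Proposition \ref{prop.limit}}

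We check that $\psi$ satisfies the hypotheses of Theorem \ref{thm.3}. If $L<\infty$, it equals a constant $m$ on $\partial B_L$. If $L=\infty$, Lemma \ref{lem.tight} and \eqref{divcurl} bound $u_j$ in $L^4(\R^2)$. Hence $\nabla\psi-x\in L^4$ and $\nabla^2\psi-I\in L^2$.

\smallskip
\noindent\emph{Condition {\rm(a)}.} Clearly $\psi=0$ on $K$. By \eqref{key}, $\Phi_j\rightharpoonup\Phi:=\psi\Delta\psi$ in $W^{1,3/2}(G)$ for admissible $G$. By \eqref{bern} and \eqref{visc}, $\nabla\Phi=\Delta\psi\,\nabla\psi$ in $\Omega$. In a cell, the function $\Delta\psi=\Phi/\psi$ is therefore locally in $W^{1,1}$, and its gradient is zero.

\smallskip
\noindent\emph{Condition {\rm(b)}.} Suppose that $\cO$ is defined. We first show that $\Delta\psi=2$ in $\cO$. If $L=\infty$, this follows from $\Delta\psi-2\in L^2$. If $L<\infty$, then $\zeta_j=2$ on $\partial B_L$, so \eqref{key} gives $|\Phi_j-2\psi_j|\le3\eta_j$ there. The trace of $\Phi$ on $\partial B_L$ is thus $2m$, and the assertion follows because $m\ne0$.

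Now let $F=B_L\setminus\cO$ and $z\in F\setminus A$. Since $A$ is a component of the compact set $F$, we can write $F$ as a disjoint union of compact sets $F_1\supset A$ and $F_2\ni z$. Take $\chi\in C_c^\infty(B_L\setminus F_1)$ with $\chi=1$ near $F_2$, and a compact interval $I\subset(0,1)$ of regular values of $\chi$. The curves $\{\chi=t\}$, $t\in I$, foliate a compact subset of $\cO$. On this set $|\psi|$ is bounded below, and $\Phi_j-2\psi_j\rightharpoonup0$ in $W^{1,3/2}$.

By Lemma \ref{lem.curves} and \eqref{key2}, there are $s_j\in I$ such that $\max_{\{\chi=s_j\}}|\omega_j|\to0$. The set $\{\chi>s_j\}$ is relatively compact in $\Omega$, so the maximum principle gives $\omega_j\to0$ uniformly near $z$. Hence $\Delta\psi=2$ near $z$.

\smallskip
\noindent\emph{Strong convergence.} By Theorem \ref{thm.3}, $\psi=\psi_\rho$ for some finite $\rho\in[R,L]$. Thus $\omega_j\rightharpoonup2\,\one_{B_\rho}$ in $L^2(B_L)$. By \eqref{budget}, and by Lemma \ref{lem.tight} if $L=\infty$,
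\[
4\pi\rho_j^2=\int\omega_j^2=2\int\omega_j\ \longrightarrow\ 4\pi\rho^2=\int(2\,\one_{B_\rho})^2\,.
\]
So $\rho_j\to\rho$, and $\omega_j$ converges strongly in $L^2$. Using Lemma \ref{lem.tight} again if $L=\infty$, we see that the right side of \eqref{divcurl} tends to zero. \qed

\subsection{Proof of Theorems \ref{thm.1} and \ref{thm.2}}

The bounds $\rho\le L$ and \eqref{rho.speed} are contained in Proposition \ref{prop.torque}. Suppose that one of the assertions for large $\alpha$ fails. Then there is a sequence of solutions with $\alpha_j\to\infty$ and $\rho_j$ bounded, each of which violates $\rho_j\ge R-\varepsilon$ or \eqref{main}. This contradicts Proposition \ref{prop.limit}.

It remains to prove existence for $L<\infty$. Let $\mathcal V$ be the space of solenoidal fields in $H^1(B_L)$ which vanish on $K$ and are tangent to $\partial B_L$. On $\mathcal V$ the norm $\|\rot v\|_{L^2}$ is equivalent to the $H^1$ norm. The Coriolis and centrifugal terms are gradients, so the weak form of the problem for $v=u-x^\perp\in\mathcal V$ is
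\[
\nu\int_\Omega(\rot v+2)\rot\phi+\int_\Omega(v\cdot\nabla v)\cdot\phi=0\qquad\text{for all }\phi\in\mathcal V\,.
\]
The choice $\phi=v$ gives $\|\rot v\|_{L^2}\le2|\Omega|^{1/2}$, and Galerkin's method yields a weak solution. It is smooth on $\overline\Omega$ by the regularity theory of the Stokes system. The condition $\omega=0$ on $\partial B_L$ is the natural boundary condition of this formulation. \qed

\appendix

\section{Decay of the vorticity: proof of Lemma \ref{lem.decay}}\label{app}

Divide $x$ and $u$ by $\ell$, and $\psi$, $\Phi$, $\nu$, $c_0$ by $\ell^2$. This preserves \eqref{bern}, so we may assume that $\ell=1$ and $\nu\le1$. For $|x|\ge1$ put $\sigma=(2\psi+c_0)^{1/2}$. By \eqref{hyp.decay},
\[
\tfrac12|x|^2\le\sigma^2\le\tfrac32|x|^2\,,\qquad \partial_r\sigma\ge\tfrac13\,,\qquad |\nabla\sigma|\le3\,.
\]
Set $\sigma=0$ in $B_1$. The pair $(\sigma,\theta)$, where $\theta$ is the polar angle, is a system of coordinates on $\{\sigma>2\}$. In these coordinates $|\partial_\sigma x|\le C$, $|\partial_\theta x|\le C\sigma$, and ${\rm d}x$ is comparable to $\sigma\dd\sigma\dd\theta$. For $t\ge2$ let
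\[
\Sigma_t=\{t<\sigma<t+1\}\,,\qquad E(t)=\int_{\{\sigma>t\}}|\nabla\omega|^2\,.
\]

We begin with an energy estimate. Let $f=\min\{1,(\sigma-t)_+\}$ and $\chi=\min\{1,(2-\sigma/T)_+\}$, with $T$ large. For $k\in\R$ take $\xi=(f^2(\omega-k)+k)\chi^2$ in \eqref{weak}. The gradients of $f$ and $\chi$ are parallel to $\nabla\psi$, so the right side equals $-\frac12\int\nabla\psi\cdot\nabla^\perp(f^2\chi^2\zeta^2)=0$. Thus $\int\nabla\omega\cdot\nabla\xi=0$.

For $k=0$ this gives $\|f\chi\nabla\omega\|_{L^2}\le2\|\omega\nabla(f\chi)\|_{L^2}$, so $E$ is finite. We may then let $T\to\infty$ for any $k$, and we obtain
\begin{equation}\label{A1}
E(t+1)\le36\,\|\omega-k\|_{L^2(\Sigma_t)}^2\,.
\end{equation}
In particular $E(3)\le C\|\omega\|_{L^2}^2$.

Next we show that $\omega$ satisfies a Poincar\'e inequality on $\Sigma_t$, with a constant independent of $t$. In the coordinates $(\sigma,\theta)$, equation \eqref{bern} gives
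\[
|\partial_\sigma\Phi-\sigma\zeta|\le C|\nabla\omega|\,,\qquad |\partial_\theta\Phi|\le C\sigma|\nabla\omega|\,.
\]
Let $\beta\in C_c^\infty(t,t+1)$ be a translate of a fixed function with integral one, and put
\[
a(\theta)=\int\frac\beta\sigma\,\partial_\sigma\Phi\dd\sigma=-\int\Big(\frac\beta\sigma\Big)'\,\Phi\dd\sigma\,.
\]
We use the first expression to estimate $\zeta-a$ and the second to estimate $a'$. On $\Sigma_t$ this gives
\[
|\zeta(\sigma,\theta)-a(\theta)|+|a'(\theta)|\le C\int_t^{t+1}|\nabla\omega|(\sigma',\theta)\dd\sigma'\,.
\]
Hence $\|\zeta-\overline a\|_{L^2(\Sigma_t)}\le C\|\nabla\omega\|_{L^2(\Sigma_t)}$, where $\overline a$ is the mean of $a$.

With $k=2-\overline a$, inequality \eqref{A1} becomes $E(t+1)\le C(E(t)-E(t+1))$. So $E$ decays geometrically, and for some $c>0$,
\[
\|e^{c|x|}\nabla\omega\|_{L^2(|x|>5)}\le C\|\omega\|_{L^2(\R^2)}\,.
\]
Since $\omega\in L^2$, we have $\omega=-\int_r^\infty\partial_r\omega$ on almost every ray. Young's inequality then gives the same bound for $e^{c|x|}\omega$, which proves the first assertion. Finally, the local estimate for \eqref{vort} on the disk $B_{1/|x|}(x)$ gives $|\omega(x)|\le C_\nu|x|\,\|\omega\|_{L^2(B_1(x))}$ for large $|x|$. The right side tends to zero. \qed

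\end{document}
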